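\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Length spectra and commensurability]{Length spectra and commensurability of one-cusped hyperbolic $3$-manifolds}
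\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the length spectrum of a one-cusped hyperbolic $3$-manifold determines its commensurability class, provided that its trace field $k$ satisfies $k\cap\bar k\subset\R$. This holds, for instance, whenever $k$ has odd degree. The result answers a question of Reid for a large class of non-arithmetic manifolds. It follows that a hyperbolic knot with such a trace field is determined, up to mirror image, by the length spectrum of its complement.

The length spectrum determines the sizes of the horoballs seen from the cusp. Our main step recovers arithmetic information about the positions of these horoballs from their sizes, using Eisenstein series twisted by a Galois conjugate of the holonomy.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

By Mostow--Prasad rigidity, the lengths of the closed geodesics in a hyperbolic $3$-manifold depend only on its topology. In this paper, we study how much of the manifold can be recovered from the unlabeled list of these lengths.

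All of our hyperbolic $3$-manifolds are complete, connected, orientable, and of finite volume. The \emph{length spectrum} of $M$ is the multiset of lengths of its closed geodesics. Two manifolds are \emph{commensurable} if they have isometric finite covers, where the isometry may reverse orientation.

The length spectrum does not determine the isometry class. Counterexamples come from the arithmetic construction of Vign\'eras \cite{Vi} and the covering construction of Sunada \cite{Su}, and Garoufalidis--Reid \cite{GR} found examples with one cusp. These methods always produce commensurable manifolds, which led Reid \cite{Re1,Re2} to ask the following.

\begin{question}
\label{q:reid}
Must two hyperbolic $3$-manifolds with the same length spectrum be commensurable?
\end{question}

For arithmetic manifolds the answer is yes, by Reid \cite{Re1} and Chinburg--Hamilton--Long--Reid \cite{CHLR}. Prasad--Rapinchuk \cite{PR} extended this to many other arithmetic locally symmetric spaces, while Lubotzky--Samuels--Vishne \cite{LSV} gave counterexamples in higher rank. The positive results recover a field and an algebraic group from the spectrum. These data determine the commensurability class only in the arithmetic case.

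For non-arithmetic manifolds, the evidence has pointed the other way. Millichap \cite{Mi} used mutation to build large families of incommensurable knot complements that share their volume and their shortest geodesic lengths, and he asked whether mutation can preserve the whole spectrum. Futer--Millichap \cite{FM} then built incommensurable pairs whose spectra agree up to any given length. It is known from Kelmer \cite{Ke} that the whole spectrum determines the volume and the number of cusps.

We answer Question \ref{q:reid} for one-cusped manifolds under a condition on the \emph{trace field}, the number field generated by the traces of the holonomy.

\begin{defn}[Chiral field]
A number field $k\subset\C$ is \emph{chiral} if $k\cap\bar k\subset\R$.
\end{defn}

\begin{thm}
\label{thm:main}
Let $M$ be a hyperbolic $3$-manifold with one cusp and chiral trace field. Then every hyperbolic $3$-manifold with the same length spectrum as $M$ is commensurable with $M$.
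\end{thm}

Some comments on the statement are in order.
\begin{itemize}
\item Only real lengths are used, and nothing further is assumed about the second manifold.
\item If $k\cap\bar k$ is not real, then it has degree two over its real subfield. So every field of odd degree is chiral. So is every field of degree at least three whose only proper subfield is $\Q$, which is the generic case.
\item The manifolds in the theorem are all non-arithmetic, since a chiral field has no imaginary quadratic subfield. Apart from manifolds of very small volume, which have been enumerated, we know of no earlier result of this kind for non-arithmetic $3$-manifolds.
\item We do not settle Question \ref{q:reid} for closed manifolds, for manifolds with several cusps, or for trace fields that are not chiral.
\end{itemize}

For knots, the conclusion can be strengthened.

\begin{thm}
\label{thm:knots}
Let $K\subset S^3$ be a hyperbolic knot with chiral trace field. If the complement of a hyperbolic knot $K'$ has the same length spectrum as $S^3\setminus K$, then $K'$ is $K$ or its mirror image.
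\end{thm}

In particular, a mutation that changes the complement of such a knot always changes its length spectrum. The hypothesis holds for every hyperbolic twist knot of odd crossing number, because the degree of its trace field is the crossing number minus two \cite{HS}.

The proof passes from closed geodesics to geodesics that run from the cusp to itself. Write $M=\Gamma\backslash\HH^3$, where $-I\in\Gamma\subset\SL_2(\C)$ and $\infty$ is a parabolic fixed point. Let $\Gamma_\infty$ be its stabilizer, $\Lambda\subset\C$ the lattice of translations in $\Gamma_\infty$, and $|\Lambda|$ the area of $\C/\Lambda$. Let $\cD$ be the set of nontrivial double cosets $\Gamma_\infty\gamma\Gamma_\infty$. We always write $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. The \emph{cusp series} of $\Gamma$ is the formal sum
\[
f=\frac{\pi}{|\Lambda|}\sum_{\gamma\in\cD}[c],
\]
where $[c]$ is the class of $c$ modulo sign. Each term corresponds to a horoball in the cusp diagram, with diameter $|c|^{-2}$ and center $\gamma\infty=a/c$. The series does not record the centers. Objects attached to a second manifold $M'$ carry a prime.

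\begin{thm}
\label{thm:cusp}
Let $M$ and $M'$ have one cusp each, and suppose that $\Gamma,\Gamma'\subset\SL_2(k)$ for a chiral number field $k$. If $f=f'$, then $M$ and $M'$ are commensurable.
\end{thm}

Here is the idea. Twist the Eisenstein series of $M$ by a symmetric power of a Galois conjugate of $\Gamma$. The resulting scattering matrix is built from moments of the horoball centers, but one corner entry depends only on $f$. The functional equation relates this matrix to its inverse, so $f$ also determines a corner entry of the inverse, and that entry does involve the centers. Iterating this observation determines all the moments, up to an explicit ambiguity. From the moments we obtain congruences between elements of $\Gamma$ and $\Gamma'$. A counting argument then shows that there are too many congruences for the groups to be incommensurable.

The paper is organized as follows. Section \ref{sec:series} shows that the length spectrum determines the cusp series. Section \ref{sec:eis} computes the twisted scattering matrices. Section \ref{sec:rigid}, the heart of the paper, produces the congruences. Section \ref{sec:comm} proves Theorem \ref{thm:cusp}, and Section \ref{sec:knots} deduces Theorems \ref{thm:main} and \ref{thm:knots}.

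%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The length spectrum and the cusp series}
\label{sec:series}

We begin with notation. Put $p(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ and $w_c=\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$. Then $\Gamma_\infty=\pm p(\Lambda)$, and
\begin{equation}
\label{eq:bruhat}
\gamma=p(\gamma\infty)\,w_c\,p(-\gamma^{-1}\infty)\qquad\text{if }c\neq0 .
\end{equation}
If we conjugate so that $1\in\Lambda$ and $0$ is also a parabolic fixed point, then the entries of $\Gamma$ lie in its trace field \cite{MR}. Through Section \ref{sec:comm}, $M$ has one cusp and $\Gamma\subset\SL_2(k)$ with $k$ chiral.

We identify $\cD$ with a set of representatives for which $\gamma\infty$ and $\gamma^{-1}\infty$ lie in a fixed parallelogram. Then $\|\gamma\|\asymp|c|$ on $\cD$. The series $\sum_{\cD}|c|^{-2s}$ has abscissa of convergence $2$; see \cite{EGM}.

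\subsection{A field of Dirichlet series}

Chirality enters through the following facts.

\begin{lemma}
\label{lemma:chiral}
The absolute value is injective on $k^\times/\pm1$, and an element of $k$ with real square is real. There is an embedding $\sigma\colon k\to\C$, fixing $k\cap\R$, such that
\[
\sigma(\lambda)=\alpha\lambda+\beta\bar\lambda\quad\text{for all }\lambda\in\Lambda,\qquad\text{with }\alpha\beta\ne0 .
\]
\end{lemma}

\begin{proof}
If $x\in k$ has $|x|=1$ or $x^2\in\R$, then $\bar x\in k$, so $x$ is real. Let $\tau$ be the ratio of two independent elements of $\Lambda$. Since $\bar\tau\notin k$, the degree of $\tau$ over $k\cap\R$ is at least three. Choose $\sigma$ with $\sigma(\tau)\notin\{\tau,\bar\tau\}$. Its restriction to $\Lambda$ extends to an $\R$-linear map $z\mapsto\alpha z+\beta\bar z$. Here $\beta=0$ exactly when $\sigma(\tau)=\tau$, and $\alpha=0$ exactly when $\sigma(\tau)=\bar\tau$.
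\end{proof}

Fix this $\sigma$. Let $\cK$ be the set of formal series $\sum a_c[c]$, with $c\in k^\times/\pm1$ and $a_c\in\C$, that have two properties. First, the absolute values of the support form a discrete subset of $(0,\infty)$ with a least element and no finite accumulation point. Second, for each $n\in\Z$ the sum $\sum|a_c||\sigma(c)|^n|c|^{-t}$ converges for large $t$. We include the zero series. A nonzero series has a unique term with least $|c|$, so the geometric series shows that $\cK$ is a field.

Let $T_1,T_2,T_3$ be the automorphisms of $\cK$ that multiply $[c]$ by $c^{-2}$, $\bar c^{-2}$, and $\sigma(c)^{-2}$, respectively. By Lemma \ref{lemma:chiral}, the kernel of $T_1-T_2$ is the subfield $\cK_0$ of series supported on real $c$. All three automorphisms agree on $\cK_0$, and there we call them $T$.

Let $n\ge0$, and let $s_1,s_2\in\C$ satisfy $s_1-s_2\in n+2\Z$. The \emph{value in weight $n$} of $\sum a_c[c]$ is
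\[
\sum a_c\,\sigma(c)^n c^{-s_1}\bar c^{-s_2},\qquad\text{where } c^{-s_1}\bar c^{-s_2}=c^{s_2-s_1}|c|^{-2s_2}.
\]
On each complex line $s_1-s_2=\text{const}$, this converges for large $\re s_1$. A nonzero element of $\cK[s_1,s_2]$ has nonzero value on all but finitely many lines, because its term with least $|c|$ dominates. Hence an identity in $\cK(s_1,s_2)$ may be checked on values in any one weight.

The next lemma ensures that our series converge.

\begin{lemma}
\label{lemma:growth}
Let $\rho$ be a finite-dimensional representation of $\Gamma$ over a local field. If $\|\rho(p(\lambda))\|$ grows at most polynomially in $|\lambda|$, then $\|\rho(\gamma)\|\ll\|\gamma\|^A$ on $\Gamma$ for some $A$.
\end{lemma}

\begin{proof}
Fix $o\in\HH^3$. The geodesic from $o$ to $\gamma o$ consists of arcs in the thick part and excursions into horoballs. An excursion of length $\ell$ joins points at horospherical distance $O(e^{\ell/2})$. So $\gamma$ is a product of $O(\log(2+\|\gamma\|))$ elements of a fixed finite set and of translations $p(\lambda_i)$ with $\sum\log(2+|\lambda_i|)=O(\log(2+\|\gamma\|))$.
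\end{proof}

This applies to $\Gamma$ itself at every place of $k$. By the product formula, $|\sigma(c)|^{\pm1}$ and $|\sigma(\gamma^{\pm1}\infty)|$ are polynomially bounded in $|c|$ on $\cD$. In particular, $f\in\cK$.

\subsection{Recovering the trace field}

The following argument uses generic elements, in the spirit of \cite{CHLR,PR}.

\begin{lemma}
\label{lemma:field}
Suppose that $M'$ has a cusp and that every geodesic length of $M'$ occurs in $M$. Then the trace field of $M'$ lies in $k$ or in $\bar k$.
\end{lemma}

\begin{proof}
Conjugate $\Gamma'$ into $\SL_2(L)$, with $\infty$ a parabolic fixed point, for a Galois number field $L\supset k$. Take $\gamma\in\Gamma'$ with $c\ne0$. For $\lambda\in\Lambda'$, the element $p(\lambda)\gamma$ has trace $t(\lambda)=\operatorname{tr}\gamma+c\lambda$. As polynomials in the two integer coordinates of $\lambda$, none of $t^2-4$, $\bar t^2-4$, and their product is a square. By Hilbert's irreducibility theorem, none of their values is a square in $L$, for a Zariski dense set of $\lambda\in\Lambda'$.

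For such $\lambda$, let $\mu$ be the larger eigenvalue of $p(\lambda)\gamma$. Some element of $\Gamma$ has an eigenvalue $\nu$ with $\nu\bar\nu=\mu\bar\mu$. Apply a Galois automorphism over $L$ that fixes $\mu$ and inverts $\bar\mu$. This gives $\mu/\bar\mu=\nu^{\pm1}\bar\nu^{\pm1}$, and the signs are opposite because the left side has modulus one. Hence $\mu^2$ equals $\nu^2$ or $\bar\nu^2$, so $t(\lambda)\in k\cup\bar k$.

The conditions $t(\lambda)\in k$ and $t(\lambda)\in\bar k$ define affine subspaces of $\Q\Lambda'$, so one of them holds for all $\lambda$. The corresponding field contains both $\operatorname{tr}\gamma$ and the non-real ratio of two elements of $\Lambda'$. That ratio cannot lie in $k\cap\bar k$, so the same field works for every $\gamma$.
\end{proof}

\subsection{Recovering the cusp series}

Let $R(s)=\prod(1-e^{-s\ell})$ be the Ruelle zeta function, where $\ell$ runs over the lengths of oriented primitive closed geodesics. Let $\varphi_0$ and $\varphi_1$ be the scattering determinants attached to the trivial and the standard two-dimensional representation of $\mathrm{SO}(2)$. We use the following known facts.
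\begin{itemize}
\item The $\varphi_j$ are meromorphic of finite order and satisfy $\varphi_j(s)\varphi_j(2-s)=1$. Their non-real poles have $\re s<1$. See M\"uller \cite{Mu}.
\item One has $R(s)=Z_0(s)Z_0(s+2)/Z_1(s+1)$, where $Z_0$ and $Z_1$ are the Selberg zeta functions of the same two representations. The $Z_j$ are meromorphic and have no non-real poles. Counted with multiplicity, their non-real zeros are the non-real poles of $\varphi_j$, together with spectral zeros that are symmetric under $s\mapsto2-s$. See Gon--Park \cite[Theorem 4.6]{GP} and \cite[Section 1]{Ke}.
\item The length spectrum determines the volume and the number of cusps. See Kelmer \cite[Theorem 2]{Ke}.
\end{itemize}
By the first two facts, $R(-s)/R(s)$ and $\varphi_0(s)\varphi_0(s+2)/\varphi_1(s+1)$ have the same divisor off the real axis.

The determinants come from the Eisenstein series of $y^s$ and of the forms $y^{s-1}dz$ and $y^{s-1}d\bar z$, in upper half-space coordinates $(z,y)$. The dilation $z\mapsto z/c^2$ multiplies these by $|c|^{-2s}$, $c^{-s-1}\bar c^{-s+1}$, and $c^{-s+1}\bar c^{-s-1}$. So the usual unfolding with \eqref{eq:bruhat} gives, in weight $0$ and up to factors independent of $\Gamma$,
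\begin{equation}
\label{eq:phi}
\varphi_0(s)=f(s,s),\qquad \varphi_1(s)=f(s+1,s-1)\,f(s-1,s+1).
\end{equation}

\begin{prop}
\label{prop:series}
If $M'$ has the same length spectrum as $M$, then $M'$ has one cusp. After conjugating $\Gamma'$ by an isometry of $\HH^3$, we have $\Gamma'\subset\SL_2(k)$ and $f'=f$.
\end{prop}

\begin{proof}
By Kelmer's theorem and Lemma \ref{lemma:field}, $M'$ has one cusp and we may assume that $\Gamma'\subset\SL_2(k)$. Put $q=f'/f\in\cK$ and
\[
\chi=\frac{q\cdot T_1T_2q}{T_1q\cdot T_2q}.
\]
By \eqref{eq:phi} and the facts above, the value $\chi(s)$ of $\chi$ in weight $0$ at $(s,s)$ is meromorphic of finite order. It has no non-real zeros or poles, and $\chi(s)\chi(-s)=1$. Also, $\chi(s)$ tends to $1$ exponentially as $s\to+\infty$. So it has finitely many zeros and poles, and is a rational function times the exponential of a polynomial. The exponential convergence now forces $\chi(s)=1$. Since $|c|$ determines $[c]$, we get $\chi=1$ in $\cK$.

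Write $q=x[c_*]\exp\bigl(\sum_{|c|>1}l_c[c]\bigr)$ with $x>0$. Then $\log\chi=\sum l_c|1-c^{-2}|^2[c]$, so every $l_c$ is zero. Conjugating $\Gamma'$ by $z\mapsto c_*z$ makes $f'$ a positive multiple of $f$. The equation $\varphi_0(s)\varphi_0(2-s)=1$ shows that the multiple is $1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Eisenstein series twisted by a Galois conjugate}
\label{sec:eis}

The goal of this section is an explicit functional equation for moments of the horoball centers. For Fuchsian groups, Eisenstein series with non-unitary twists appear in work of Deitmar--Monheim \cite{DM} and Fedosova--Pohl \cite{FP}. We derive the formulas we need directly, by classical methods. Put
\[
J_s(t)=\sum_{j\ge0}\frac{t^j}{j!\,(s)_j},\qquad (s)_j=s(s+1)\cdots(s+j-1).
\]
We only apply $J_s$ to nilpotent operators.

\subsection{The scattering matrix}

Let $\rho\colon\Gamma\to\mathrm{GL}(W)$ be a finite-dimensional complex representation with $\rho(-I)=\pm1$. Suppose that $\rho(p(\lambda))=U(\lambda)$ for $\lambda\in\Lambda$, where
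\[
U(z)=\exp(zN_1+\bar zN_2)
\]
and $N_1,N_2$ are commuting nilpotent operators. Put $A_\gamma=U(-\gamma^{-1}\infty)\,\rho(\gamma)^{-1}\,U(\gamma\infty)$, and let $\mathsf N_j$ be the operator $A\mapsto N_jAN_j$. When $s_1-s_2$ is an integer with $(-1)^{s_1-s_2}=\rho(-I)$, define
\[
D_\rho(s_1,s_2)=\frac{\pi}{|\Lambda|}\sum_{\gamma\in\cD}c^{-s_1}\bar c^{-s_2}\,J_{s_1}(\mathsf N_1/c^2)\,J_{s_2}(\mathsf N_2/\bar c^2)\,A_\gamma .
\]
By Lemma \ref{lemma:growth}, this converges for large $\re s_1$. It is a nilpotent analogue of the Fourier coefficients of Niebur's Poincar\'e series \cite{Ni}.

\begin{prop}
\label{prop:FE}
On each line $s_1-s_2=\mathrm{const}$, the function $D_\rho$ continues meromorphically, and
\[
D_\rho(2-s_1,2-s_2)\,D_\rho(s_1,s_2)=-(-1)^{s_1-s_2}(s_1-1)(s_2-1).
\]
\end{prop}

\begin{proof}
In the first two steps, $s_1=s_2=s$.

\textbf{Step 1: The constant term.} We consider $\rho$-equivariant functions $\Phi\colon\HH^3\to W$ satisfying $\Delta\Phi=s(s-2)\Phi$, where $\Delta=y^2(4\partial_z\partial_{\bar z}+\partial_y^2)-y\partial_y$. The function $U(-z)\Phi(z,y)$ is $\Lambda$-periodic in $z$. Its Fourier modes, multiplied by $U(z)$, are the \emph{modes} of $\Phi$, and the zero mode is the \emph{constant term}. For $s\notin\Z$, solving the differential equation in $y$ shows that the constant term is $\Psi_sv_++\Psi_{2-s}v_-$, where $v_\pm\in W$ and
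\[
\Psi_s(z,y)=U(z)\,y^sJ_s(-y^2N_1N_2).
\]
Let $E_s=\sum_{\Gamma_\infty\backslash\Gamma}\rho(\gamma)^{-1}\Psi_s\circ\gamma$. Lemma \ref{lemma:growth} allows a comparison with the ordinary Eisenstein series. It shows that for large $\re s$ the sum converges, and $E_s-\Psi_s=O(y^{A-\re s})$ in the cusp for some fixed $A$. We claim that $E_s$ has constant term
\begin{equation}
\label{eq:constant}
\Psi_s+\Psi_{2-s}\,D_\rho(s,s)/(s-1).
\end{equation}

By unfolding and \eqref{eq:bruhat}, the double coset of $\gamma\in\cD$ contributes
\[
\frac1{|\Lambda|}\int_\C U(-z)\,A_\gamma\,\Psi_s(w_c(z,y))\,d^2z
\]
to the constant term at $(0,y)$. To evaluate the integral, we use the identity
\[
\Psi_s(z,y)=J_s(N_1\partial_\xi)\,J_s(N_2\partial_{\bar\xi})\Bigl(\frac{y}{|1-\xi z|^2+|\xi|^2y^2}\Bigr)^s\,\Big|_{\xi=0}.
\]
It holds because both sides are eigenfunctions of the form $y^s$ times a polynomial in $z,\bar z,y^2$, and both have leading term $y^sU(z)$. Composing with $w_c$ turns the kernel into $|c|^{-2s}y^s(|z+\xi/c^2|^2+y^2)^{-s}$. After the substitution $z\mapsto z-\xi/c^2$, the variable $\xi$ appears only in a factor $U(\xi/c^2)$ to the left of $A_\gamma$. Differentiating gives the summand of $D_\rho$. The remaining factor is computed by expanding $U(-z)$ into monomials:
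\[
\int_\C U(-z)\Bigl(\frac{y}{|z|^2+y^2}\Bigr)^s d^2z=\frac{\pi}{s-1}\,y^{2-s}J_{2-s}(-y^2N_1N_2).
\]
This proves \eqref{eq:constant}.

\textbf{Step 2: Continuation.} We follow the truncation method of Lax--Phillips and Colin de Verdi\`ere \cite{LP,CdV}. Choose a basis in which $N_1$ and $N_2$ are strictly upper triangular, and put $\Theta=\diag(y^{-1},y^{-2},\dots)$. Give the flat bundle a metric for which the columns of $U(z)\Theta$ are orthonormal in the cusp. We have $\Theta^{-1}N_j\Theta=O(1/y)$. So in this frame $\Delta$ is the scalar Laplacian plus a first-order operator whose coefficients are bounded and independent of $z$.

Fix a large $y_0$. Let $\mathcal H$ be the space of sections of Sobolev class $H^1$ whose constant term vanishes for $y\ge y_0$. It embeds compactly in $L^2$, by the Poincar\'e inequality on the shrinking cusp tori. Hence $s(s-2)-\Delta$ defines a holomorphic family of Fredholm operators $\mathcal H\to\mathcal H^*$. These are invertible for large real $s$, and therefore for all $s$ outside a discrete set.

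Given $v\in W$, take a compactly supported smooth section with constant term $U(z)v$ at height $y_0$. For $s$ as above, it has a unique correction by an element of $\mathcal H$ that solves the eigenvalue equation weakly against $\mathcal H$. The result is an eigenfunction below height $y_0$, and its nonzero modes solve the equation throughout the cusp. Continue its constant term above $y_0$ by the differential equation in $y$. We conclude that there is a unique eigenfunction with nonzero modes in $H^1$ and with constant term $U(z)v$ at height $y_0$.

Write the constant term of this eigenfunction as $\Psi_sC_+(s)v+\Psi_{2-s}C_-(s)v$. The matrices $C_\pm$ are meromorphic, and uniqueness gives $C_\pm(2-s)=C_\mp(s)$. For large $\re s$, the columns of $E_s$ are eigenfunctions of this kind. By \eqref{eq:constant}, $C_+$ is then invertible and $D_\rho(s,s)=(s-1)C_-(s)C_+(s)^{-1}$. This proves the proposition on the line $s_1=s_2$.

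\textbf{Step 3: The other lines.} We use the translation principle. Let $\hat\rho$ be the tensor product of $\rho$ with the standard representation. In block form,
\[
\hat N_1=\begin{pmatrix}N_1&1\\0&N_1\end{pmatrix},\qquad
\hat N_2=\begin{pmatrix}N_2&0\\0&N_2\end{pmatrix},\qquad
\hat A_\gamma=\begin{pmatrix}0&A_\gamma/c\\-cA_\gamma&0\end{pmatrix}.
\]
Write $J$ and $J'$ for $J_s$ and its derivative, evaluated at $\mathsf N_1/c^2$. The equation $tJ_s''+sJ_s'=J_s$ gives
\[
J_s(\hat{\mathsf N}_1/c^2)\hat A_\gamma=
\begin{pmatrix}-(J'A_\gamma)N_1/c&(s-1)J'A_\gamma/c\\-cJA_\gamma&-N_1(J'A_\gamma)/c\end{pmatrix}.
\]
Now use $J_s'=J_{s+1}/s$ and $J_{s-1}=J_s+tJ_{s+1}/(s(s-1))$. With $Q(s)=\left(\begin{smallmatrix}1&0\\-N_1/(s-1)&1\end{smallmatrix}\right)$, we obtain
\[
D_{\hat\rho}(s_1,s_2)=Q(s_1)\begin{pmatrix}0&\frac{s_1-1}{s_1}D_\rho(s_1+1,s_2)\\-D_\rho(s_1-1,s_2)&0\end{pmatrix}Q(s_1).
\]
Since $Q(2-s)=Q(s)^{-1}$, the proposition for $\hat\rho$ on one line implies it for $\rho$ on the two adjacent lines. Induction on $|s_1-s_2|$ finishes the proof.
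\end{proof}

\subsection{Moments of the horoball centers}

The function $u(z)=\sigma(z)-\alpha z-\beta\bar z$ on $k$ is additive and vanishes on $\Lambda$. Define the \emph{moments} $m_{ij}\in\cK$ of $\Gamma$ by
\[
\sum_{i,j\ge0}m_{ij}X^iY^j=\frac\pi{|\Lambda|}\sum_{\gamma\in\cD}e^{u(\gamma\infty)X+u(\gamma^{-1}\infty)Y}\,[c].
\]
Then $m_{00}=f$, and replacing $\gamma$ by $\gamma^{-1}$ shows that $m_{ij}=m_{ji}$.

We identify a matrix, indexed from $0$, with its generating series in $X$ and $Y$. For any infinite matrix $m$ over $\cK$ and any $n\ge0$, put
\[
F_n[m]=J_{s_1}(-\alpha^2XYT_1)\,J_{s_2}(-\beta^2XYT_2)\,J_{-n}(-XYT_3)\,m\pmod{X^{n+1},\,Y^{n+1}}.
\]
This is a square matrix of size $n+1$ over $\cK(s_1,s_2)$. Its zeroth row and column are those of $m$. Let $\Omega$ be the antidiagonal matrix with $\Omega_{i,n-i}=(-1)^i$, and put $\kappa_n=-(s_1-1)(s_2-1)/n!^2$. A superscript $\vee$ denotes the substitution $(s_1,s_2)\mapsto(2-s_1,2-s_2)$ in a meromorphic function.

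\begin{defn}[Solution]
A matrix $m$ with $m_{00}\ne0$ is a \emph{solution} if, for every $n$, the value of $F=F_n[m]$ in weight $n$ continues meromorphically on each line and satisfies $F^\vee\,\Omega\,F^t=\kappa_n\Omega$. Equivalently,
\begin{equation}
\label{eq:entries}
F^\vee_{ij}=(-1)^{i+j}\kappa_n\,(F^{-1})_{n-j,\,n-i}.
\end{equation}
\end{defn}

\begin{prop}
\label{prop:solution}
The moments of $\Gamma$ form a solution.
\end{prop}

\begin{proof}
Let $\rho$ be the $n$th symmetric power of $\gamma\mapsto\sigma(\gamma)$. Write the $n$th symmetric power of $p(z)$ as $e^{zE}$. Then $N_1=\alpha E$ and $N_2=\beta E$, and \eqref{eq:bruhat} gives
\[
A_\gamma=e^{u(\gamma^{-1}\infty)E}\,w_{\sigma(c)}^{-1}\,e^{-u(\gamma\infty)E}.
\]
Use the basis $e_j=E^je_0$, where $e_0$ is a lowest weight vector. In this basis,
\[
w_c^{-1}e_{n-j}=\frac{n!\,(-c)^n}{j!\,(-n)_j\,c^{2j}}\,e_j .
\]
Encode an endomorphism $A$ by the generating series of $A\Omega^{-1}$. Left and right multiplication by $E$ become multiplication by $X$ and $-Y$, and $w_c^{-1}$ becomes $n!(-c)^nJ_{-n}(-XY/c^2)$. Hence $D_\rho=(-1)^nn!\,F_n[m]\,\Omega$. Since $\Omega^2=(-1)^n$ and $F_n[m]$ is symmetric, Proposition \ref{prop:FE} gives the result.
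\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Recovering horoball centers from the cusp series}
\label{sec:rigid}

We first prove that a symmetric solution is essentially determined by the single entry $m_{00}$. We then apply this to $\Gamma$ and $\Gamma'$.

\subsection{Rigidity of solutions}

By \eqref{eq:entries}, the class of solutions is preserved by transposition. It is also preserved by the \emph{rescaling} $m^{(\zeta)}_{ij}=\zeta^{i-j}m_{ij}$, for any $\zeta\in\C^\times$.

A \emph{gauge matrix} is an infinite lower triangular matrix with entries $g_{ij}=T^jg_{i-j}$, where $g_0=1$ and every $g_i\in\cK_0$. Gauge matrices form a group, which is preserved by rescaling. The relation $g_{i+1,j+1}=Tg_{ij}$ says that left multiplication by $g$ commutes with each operator $XYT_x$. Therefore
\begin{equation}
\label{eq:gauge}
F_n[gm]=g\,F_n[m],
\end{equation}
where $g$ is truncated to size $n+1$ on the right.

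The \emph{$r$-corner} of a matrix consists of its entries with $i,j<r$. We write
\[
\psi_i=m_{i0}/m_{00},\qquad\psi_j^*=m_{0j}/m_{00},\qquad\nabla=T_1-T_2 .
\]
Recall that $\ker\nabla=\cK_0$.

\begin{lemma}
\label{lemma:step}
Let $m$ and $m'$ be solutions with the same $r$-corner, where $r\ge1$.
\begin{enumerate}
\item For $i,j\le r$, the quantity $m_{ij}-m_{00}\psi_i\psi_j^*$ is the same for $m$ and $m'$.
\item For $i,j\le r$, the product $\nabla\psi_i\cdot\nabla\psi_j^*$ is the same for $m$ and $m'$.
\item Suppose that $\delta=\psi_r'-\psi_r$ lies in $\cK_0$, and let $t\in\C$. Then there is a gauge matrix $g$, with $g_1=\dots=g_{r-1}=0$ and $g_r=t\delta$, such that left multiplication by $g$ and right multiplication by $g^t$ preserve the class of solutions. Here $g^t$ is the transpose.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n\ge r$, and put $F=F_n[m]$ and $F'=F_n[m']$. These matrices have the same $r$-corner. By analytic continuation, so do $F^\vee$ and $F'^\vee$. By \eqref{eq:entries},
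\begin{equation}
\label{eq:block}
F^{-1}\text{ and }F'^{-1}\text{ have the same lower right $r\times r$ block.}
\end{equation}
Let $S_{ij}=F_{ij}-m_{00}\psi_i\psi_j^*$, for $1\le i,j\le n$, be the Schur complement of $F_{00}$ in $F$.

\textbf{(1):} Take $n=r$. The block in \eqref{eq:block} is $S^{-1}$, so $S=S'$. The difference $F_{ij}-m_{ij}$ involves only the $r$-corner of $m$, and the claim follows.

\textbf{(2):} Take $n=r+1$. Put $b_1=-\alpha^2T_1m_{00}/s_1$ and $b_2=-\beta^2T_2m_{00}/s_2$. These are algebraically independent over $\cK$, because $\alpha\beta\neq0$. Write $\equiv$ for equality up to an element of $\cK$. For $0\le i,j\le r$, the definition of $F_n$ and part (1) give
\begin{gather*}
S_{i+1,1}\equiv\sum_{x=1,2}b_xT_x\psi_i,\qquad S_{1,j+1}\equiv\sum_{x=1,2}b_xT_x\psi_j^*,\\
S'_{i+1,j+1}-S_{i+1,j+1}\equiv\sum_{x=1,2}b_xT_x\bigl(\psi_i'\psi_j'^*-\psi_i\psi_j^*\bigr).
\end{gather*}
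In the last formula, the terms of order two or more in $XY$ cancel, since they involve only the $r$-corner. Also, $S_{11}\equiv b_1+b_2$ is nonzero, and $S'_{11}=S_{11}$ by (1). So the block in \eqref{eq:block} is the inverse of the Schur complement of $S_{11}$ in $S$. Hence, for $1\le i,j\le r$,
\[
S_{11}\bigl(S'_{i+1,j+1}-S_{i+1,j+1}\bigr)=S'_{i+1,1}S'_{1,j+1}-S_{i+1,1}S_{1,j+1}.
\]
Comparing coefficients of $b_1b_2$ gives $\nabla\psi'_i\cdot\nabla\psi_j'^*=\nabla\psi_i\cdot\nabla\psi_j^*$.

\textbf{(3):} Take $n=r$ again. Let $(v_0,\dots,v_r)$ be the last row of $F^{-1}$, scaled so that $v_r=1$. This is possible by \eqref{eq:entries}, which also gives $\psi_r^\vee=(-1)^rv_0$. Pairing the row with the zeroth column of $F$ gives $v_0=-\sum_{i\ge1}v_i\psi_i$. By \eqref{eq:block}, the entries $v_1,\dots,v_r$ are the same for $m$ and $m'$. Thus $\delta^\vee=-(-1)^r\delta$ in weight $r$.

Write $\delta=\sum\delta_c[c]$ with $c>0$, and put $\hat\delta(x)=\sum\delta_cc^{-x}$. Since $\sigma$ fixes $k\cap\R$, the value of $T^i\delta$ in any weight $n$ is $\hat\delta(s_1+s_2-n+2i)$. We have just shown that $\hat\delta$ is meromorphic and that $\hat\delta(4-2r-x)=-(-1)^r\hat\delta(x)$. It follows that
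\[
(T^i\delta)^\vee=-(-1)^r\,T^{n-r-i}\delta\qquad\text{in every weight }n.
\]
Let $G$ be the matrix whose only nonzero entries are $G_{i+r,i}=t\,T^i\delta$. The last identity says that $G^\vee\Omega+\Omega G^t=0$ in size $n+1$ and weight $n$. So the gauge matrix $g=\exp G$ satisfies $g^\vee\Omega g^t=\Omega$. By \eqref{eq:gauge}, left multiplication by $g$ preserves solutions. Transposing gives the statement for right multiplication.
\end{proof}

\begin{thm}
\label{thm:rigid}
Let $m$ and $m'$ be symmetric solutions with $m_{00}=m'_{00}$. Then there are a root of unity $\zeta$ and a gauge matrix $g$ such that $m'$ and $g\,m^{(\zeta)}$ have the same zeroth column.
\end{thm}

\begin{proof}
We modify $m$ and $m'$ in stages $r=1,2,\dots$, keeping both of them solutions. At the start of stage $r$ they have the same $r$-corner. At first, both are symmetric and the common corner is diagonal. While this remains true, Lemma \ref{lemma:step}(2) gives $\nabla\psi'_r=\pm\nabla\psi_r$, and there are two cases.

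\textbf{Case 1: $\nabla\psi_r=0$.} The solutions $m$ and $m^{(2)}$ have the same $r$-corner, and for this pair $\delta=(2^r-1)\psi_r\in\cK_0$. Lemma \ref{lemma:step}(3) gives $g$ with $g_r=-\psi_r$. Replacing $m$ by $gmg^t$ keeps it symmetric and makes $\psi_r=0$. Do the same for $m'$. Now apply Lemma \ref{lemma:step}(1) to the pairs $(m,m')$ and $(m,m^{(2)})$. It shows that the $(r+1)$-corners are equal and diagonal, so we continue as before.

\textbf{Case 2: $\nabla\psi_r\ne0$.} Call this index $r_0$. Choose $\zeta$ with $\zeta^{r}=\nabla\psi'_r/\nabla\psi_r=\pm1$, and replace $m$ by $m^{(\zeta)}$. The $r$-corner is diagonal, so it does not change. We now have
\begin{equation}
\label{eq:flat}
\psi'_r-\psi_r\in\cK_0\qquad\text{and}\qquad\psi_r'^*-\psi_r^*\in\cK_0 .
\end{equation}
Apply Lemma \ref{lemma:step}(3) to $(m,m')$ and to their transposes. This lets us multiply $m$ on the left and on the right so that $\psi_r=\psi'_r$ and $\psi_r^*=\psi_r'^*$. By Lemma \ref{lemma:step}(1), the $(r+1)$-corners then agree.

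At every stage $r>r_0$, both $\nabla\psi_{r_0}$ and $\nabla\psi^*_{r_0}$ are nonzero and are shared by $m$ and $m'$. So Lemma \ref{lemma:step}(2), with $(i,j)=(r,r_0)$ and $(r_0,r)$, gives \eqref{eq:flat} directly. We proceed as in Case 2, with no further rescaling.

The gauge matrices used at stage $r$ have the identity as their $r$-corner, so their products converge entrywise. In the limit, the two modified solutions are equal. Right multiplication by a transposed gauge matrix does not affect the zeroth column, and the theorem follows. If Case 2 never occurs, we take $\zeta=1$.
\end{proof}

\subsection{From moments to congruences}

For the rest of this section and all of the next, assume the hypotheses of Theorem \ref{thm:cusp}. Use the same $\sigma$ for both groups. It defines numbers $\alpha',\beta'$ and moments $m'$ for $\Gamma'$, and the proof of Proposition \ref{prop:solution} applies to them.

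In weight $1$, equation \eqref{eq:entries} shows that $f$ determines
\[
1/(F^{-1})_{11}=-\alpha^2T_1f/s_1-\beta^2T_2f/s_2+(\text{an element of }\cK).
\]
Hence $\alpha'^2=\alpha^2$ and $\beta'^2=\beta^2$. So $m$ and $m'$ are solutions in the same sense, and Theorem \ref{thm:rigid} provides $\zeta$ and $g$.

Let $L\subset\C$ be a Galois number field containing $k$ and $\sqrt\zeta$. Extend $\sigma$ to an automorphism of $L$, and put $\zeta_0=\sigma^{-1}(\zeta)$. Let $[c_0]$ be the term of $f$ with least absolute value. Put $\cO=\cO_L[1/N]$, where the integer $N$ is divisible enough that:
\begin{itemize}
\item $\Gamma,\Gamma'\subset\SL_2(\cO)$ and $\alpha,\beta\in\cO$;
\item $c_0$ is a unit, and each of $\Lambda$ and $\Lambda'$ contains a unit;
\item every prime $p\le2[L:\Q]$ divides $N$.
\end{itemize}
We call $c\in\cO$ \emph{primitive} if $\sigma(c)$ and $c\bar c$ generate the unit ideal.

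\begin{prop}
\label{prop:match}
To each $\gamma\in\cD$ with $c$ primitive, one can assign $\gamma'\in\cD'$ such that
\[
[c']=[c]\qquad\text{and}\qquad\gamma'\infty-\zeta_0\cdot\gamma\infty\in\cO .
\]
The fibers of this assignment have bounded size.
\end{prop}

\begin{proof}
Write $\sum_im_{i0}X^i=\sum_cf_c(X)[c]$. Thus $f_c(X)$ is $\pi/|\Lambda|$ times the finite sum of $e^{u(\gamma\infty)X}$ over the $\gamma\in\cD$ with entry $\pm c$. Also write $\sum_ig_iX^i=\sum_{x}G_x(X)[x]$, where $x$ runs over positive elements of $k$. Theorem \ref{thm:rigid} says that
\begin{equation}
\label{eq:conv}
f'_c(X)=\sum_xG_x(X)\,f_{c/x}(\zeta X/x^2)\qquad\text{for all }c .
\end{equation}
Since $g_0=1$, we have $G_1(0)=1$ and $G_x(0)=0$ for $x\ne1$.

Let $\Sigma$ be the monoid generated by the positive $x$ for which $[c_0x]$ occurs in $f$. It lies in $\cO\cap[1,\infty)$ and has finitely many elements below any bound.

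\textbf{Claim 1:} $G_x=0$ for $x\notin\Sigma$.

Otherwise, take the least $i$ for which $g_i$ has a term outside $\Sigma$, and then the least such term $[x]$. Compare coefficients of $X^i$ in \eqref{eq:conv}, with $c=c_0x$. The left side vanishes, because $f'=f$. On the right, an index $x'$ can contribute only if $x/x'\in\Sigma$, and then $x'\le x$ and $x'\notin\Sigma$. By minimality, there is exactly one nonzero contribution, namely the coefficient of $[x]$ in $g_i$ times $f_{c_0}(0)$. This is a contradiction.

In particular, the sums in \eqref{eq:conv} are finite. Identify finite sums of exponentials $e^{vX}$, $v\in L$, with the group ring $\C[L]$ of the additive group.

\textbf{Claim 2:} If $x\in\Sigma$ is a unit, then $G_x=P/Q$ with $P,Q\in\C[\cO]$ and $Q(0)\ne0$.

Take $c=c_0x$ in \eqref{eq:conv}. In each nonzero term, both $x'$ and $c/x'$ are units. For a unit $c$, the sums $f_c$ and $f'_c$ lie in $\C[\cO]$. Since $f_{c_0}(0)\ne0$, we can solve for $G_x$, and the claim follows by induction on $x$.

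Now let $c$ be primitive. If $x$ contributes to \eqref{eq:conv}, then $x$ divides $c$, and $x=\sigma(x)$ divides $\sigma(c)$. So $x$ is a unit. Clear denominators using Claim 2, and apply the ring homomorphism $\C[L]\to\C[L/\cO]$. It sends $P\in\C[\cO]$ to the scalar $P(0)$. We find that $f'_c(X)$ and $f_c(\zeta X)$ have the same image in $\C[L/\cO]$.

Thus, among the double cosets with entry $\pm c$, the multisets $\{u'(\gamma'\infty)\}$ and $\{\zeta u(\gamma\infty)\}$ agree modulo $\cO$, up to the constant factor $|\Lambda'|/|\Lambda|$ in the multiplicities. Choose an assignment with bounded fibers such that $u'(\gamma'\infty)\equiv\zeta u(\gamma\infty)$ modulo $\cO$. Both $\gamma\infty$ and $\gamma'\infty$ lie in $c^{-1}\cO$. By the definition of $u$,
\[
\sigma(\gamma'\infty-\zeta_0\cdot\gamma\infty)\in\sigma(c)^{-1}\cO\cap(c\bar c)^{-1}\cO=\cO . \qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

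\section{From congruences to commensurability}
\label{sec:comm}

Proposition \ref{prop:match} relates $\gamma$ to $\gamma'$ through translations by elements of $\cO$. We show that the same translations occur for so many $\gamma$ that the groups must be commensurable.

Let $V$ be the set of places of $L$ that are archimedean or divide $N$. Normalize the absolute values so that the product formula holds, and let $\|\gamma\|_v$ be the largest absolute value of an entry of $\gamma$. Put
\[
H(\gamma)=\prod_{v\in V}\|\gamma\|_v,\qquad\Nm(c)=\prod_{v\in V}|c|_v .
\]
By Lemma \ref{lemma:growth}, there is a constant $A$ such that $1\le\Nm(c)\le H(\gamma)\ll|c|^A$ on $\cD$ and on $\cD'$. From now on, $X$ is a large real number.

\subsection{Primitive entries are plentiful}

\begin{lemma}
\label{lemma:sieve}
There is a constant $C$ with the following property. Let $\epsilon>0$ and let $X$ be sufficiently large. To each $\gamma\in\cD$ with $|c|\le X$, one can assign $\tilde\gamma\in\cD$ such that $\tilde c$ is primitive and
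\[
|\tilde c|\le X^{1+\epsilon},\qquad|\tilde c|_v\ge\|\gamma\|_v/C\quad\text{for all }v\in V .
\]
The fibers of this assignment have size at most $X^\epsilon$. The same holds for $\cD'$.
\end{lemma}

\begin{proof}
Fix $|V|+1$ elements $\gamma_i\in\Gamma$ whose first columns $\mathbf v_i$ are pairwise independent. At a given place, a linear map $B$ on $L_v^2$ satisfies $\|B\mathbf v_i\|_v\gg\|B\|_v$ for all but at most one $i$. Apply this first to $\gamma$, to choose $\mathbf v_l$, and then to $\det(\,\cdot\,,\gamma\mathbf v_l)$. We obtain $\eta=\gamma_i^{-1}\gamma\gamma_l$ whose lower left entry satisfies $|c_\eta|_v\gg\|\gamma\|_v$ for all $v\in V$.

Fix $\gamma_*\in\Gamma$ with lower left entry $c_0$, a unit $\omega\in\Lambda$, and an element $\tau\in\Lambda$ independent of $\omega$. For $\lambda\in\{0,\tau,2\tau\}$ and $j\in\Z$, the lower left entry of $\eta\,p(\lambda+j\omega)\gamma_*$ is
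\[
c(j)=P(j+\xi),\qquad\text{where }P=c_\eta c_0\omega\text{ and }\xi=(\lambda+\gamma_*\infty-\eta^{-1}\infty)/\omega .
\]
The elements $P$ and $P\xi$ generate the unit ideal of $\cO$. Since $\alpha\beta\ne0$, the number $\sigma(\tau/\omega)$ differs from $\tau/\omega$ and from its complex conjugate. So we can choose $\lambda$ with $\sigma(\xi)\notin\{\xi,\bar\xi\}$.

A prime ideal that divides both $\sigma(c(j))$ and $c(j)\overline{c(j)}$ must divide
\[
P\sigma(P)(\sigma(\xi)-\xi)\cdot\bar P\sigma(P)(\sigma(\xi)-\bar\xi).
\]
This is a nonzero element of $\cO$, independent of $j$, with norm at most $X^{O(1)}$. Hence only $O(\log X/\log\log X)$ rational primes $p\nmid N$ are involved. Put $e=[L:\Q]$. For each such $p$, we exclude those $j$ for which a prime over $p$ divides $\sigma(c(j))$. They form at most $e$ classes modulo $p$. For each prime $p\mid N$, we fix a power $p^t>2e$ and exclude those $j$ with $|j+\xi|_v\le|p^t|_v$ for some $v\mid p$. They form at most $e$ classes modulo $p^t$.

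There are $\nu=o(\log X)$ coprime moduli, each larger than $2e$. By inclusion--exclusion, at least $2^{-\nu}X^{\epsilon/7}-(1+e)^\nu$ integers in $[1,X^{\epsilon/7}]$ remain. This exceeds $e$ for large $X$. So some remaining $j$ also satisfies $|j+\xi|_v\gg1$ at every archimedean place. Let $\tilde\gamma$ represent the double coset of $\eta\,p(\lambda+j\omega)\gamma_*$.

Only the bound on the fibers remains. The element $\eta\,p(\lambda+j\omega)\gamma_*$ has norm $O(X^{\epsilon/7}|\tilde c|)$, and a double coset contains $O(X^{4\epsilon/7})$ such elements. Each of them arises from $O(X^{\epsilon/7})$ choices of $(i,l,\lambda,j)$. The same proof works for $\Gamma'$, since $\alpha'\beta'\ne0$.
\end{proof}

Call $v\in V$ \emph{bounded} if $\Gamma$ is bounded in $\SL_2(L_v)$. Such a place is finite, because $\Gamma$ contains translations. Since $f=f'$, Lemma \ref{lemma:sieve} shows that $\Gamma'$ is also bounded at every bounded place.

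\subsection{Intersections of incommensurable lattices}

The next lemma combines Furstenberg's lemma on invariant measures \cite{Fu} with the link between amenability and the bottom of the spectrum that goes back to Brooks \cite{Br}. Its point is the uniformity in $g$.

\begin{lemma}
\label{lemma:gap}
Suppose that $M$ and $M'$ are incommensurable. Let $\cB\subset\SL_2(\cO)$ be a union of double cosets $\Gamma g\Gamma'$ that is bounded at every bounded place. Then there is $\eta>0$ such that
\[
\#\{\gamma\in\Gamma\cap g\Gamma'g':\|\gamma\|\le X\}\ll X^{4-\eta},
\]
uniformly in $g\in\cB$ and $g'\in\SL_2(\C)$.
\end{lemma}

\begin{proof}
Let $\cX=\cB/\Gamma'$. Represent each coset by an element $g$ of least norm in $\SL_2(\C)$.

\textbf{Claim 1:} There is no $\Gamma$-invariant mean on $\cX$.

Such a mean is an invariant probability measure on the space of ultrafilters on $\cX$. By Furstenberg's lemma, an unbounded Zariski dense subgroup of $\SL_2$ over a local field preserves no probability measure on $\PP^1$. So an invariant Borel set of ultrafilters is null if it has an equivariant Borel map to $\PP^1(L_v)$ for an unbounded place $v$.

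First consider the ultrafilters along which $\|g\|\to\infty$. Along these, $g\Gamma'$ escapes into the cusp of $\SL_2(\C)/\Gamma'$, so the shortest first column of an element of $g\Gamma'$ tends to zero. Its direction is unique, because two independent first columns have determinant at least $|c_0|$ in modulus. The limiting direction is an equivariant map to $\PP^1(\C)$. So these ultrafilters form a null set.

Along any other ultrafilter, $g$ is bounded in $\SL_2(\C)$. For fixed $\gamma\in\Gamma$, the representative of $\gamma g\Gamma'$ is then $\gamma g\gamma'$, where $\gamma'$ is bounded and hence constant along the ultrafilter. Suppose that $\|g\|_v\to\infty$ for some $v\in V$, which is then an unbounded place. The projective limit of $g$ at $v$ has rank one. Its image line is unaffected by $\gamma'$, so it defines an equivariant map to $\PP^1(L_v)$. These ultrafilters also form a null set.

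The group $\SL_2(\cO)$ is discrete in $\prod_{v\in V}\SL_2(L_v)$, so all remaining ultrafilters are principal. Thus the measure lives on the countable set $\cX$, and some orbit is finite. For $g$ in that orbit, $\Gamma\cap g\Gamma'g^{-1}$ has finite index in $\Gamma$. It is then a lattice, so it also has finite index in $g\Gamma'g^{-1}$. This contradicts incommensurability.

\textbf{Claim 2:} The bottom of the spectrum of $M_g=(\Gamma\cap g\Gamma'g^{-1})\backslash\HH^3$ has a positive lower bound that is independent of $g\in\cB$.

Otherwise there are $\Gamma$-equivariant maps $\phi_i\colon\HH^3\to\ell^2(\cX)$ with $\int_M\|\phi_i\|^2=1$ and $\int_M\|d\phi_i\|^2\to0$. Since $0$ is an isolated eigenvalue of $M$, the functions $\|\phi_i\|$ converge in $L^2(M)$ to a positive constant. Take a ball in $\HH^3$, and apply the Poincar\'e inequality on a larger ball that contains its translates by a finite generating set of $\Gamma$. It shows that the averages of $\phi_i$ over the first ball are almost invariant vectors in $\ell^2(\cX)$, with norms bounded below. They give an invariant mean, contrary to Claim 1.

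By Claim 2, there is $s_0\in(1,2)$ such that the spectrum of every $M_g$ lies in $[s_0(2-s_0),\infty)$. Consider the operator on $L^2(M_g)$ that integrates over balls of radius $R$ in $\HH^3$. The standard bound on spherical functions shows that its norm is $O(e^{s_0R})$. A nonempty set $\Gamma\cap g\Gamma'g'$ is a coset $(\Gamma\cap g\Gamma'g^{-1})\gamma_1$ with $\gamma_1\in\Gamma$. Fix a small ball about $o\in\HH^3$ that embeds in $M$. Pair the operator with the indicator functions of the images in $M_g$ of this ball and of its $\gamma_1$-translate. We find that $O(e^{s_0R})$ elements of the coset satisfy $d(o,\gamma o)\le R$. Since $\|\gamma\|^2\asymp e^{d(o,\gamma o)}$, the lemma holds with $\eta=4-2s_0$.
\end{proof}

\subsection{The counting argument}

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Suppose that $M$ and $M'$ are incommensurable. Call $c$ \emph{good} if it is primitive and $|c|_v\ge1/C$ at every finite $v\in V$. The entries $\tilde c$ in Lemma \ref{lemma:sieve} are good.

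Let $\gamma\in\cD$ have good entry $c$. Take $\gamma'$ from Proposition \ref{prop:match}, with its sign chosen so that $c'=c$. Then $a'\equiv\zeta_0a$ modulo $c$. Since $ad\equiv1\equiv a'd'$, we also have $d'\equiv d/\zeta_0$. So
\[
x=(a'-\zeta_0a)/c\qquad\text{and}\qquad y=(d'-d/\zeta_0)/c
\]
lie in $\cO$. With $h=\diag(\zeta_0^{1/2},\zeta_0^{-1/2})$, we have
\begin{equation}
\label{eq:xy}
\gamma'=p(x)\,h\,\gamma\,h\,p(y).
\end{equation}
As $c$ is good, $x$ is uniformly bounded at every bounded place. Let $\cB$ be the union of the double cosets $\Gamma h^{-1}p(-x)\Gamma'$ that arise, and take $\eta$ from Lemma \ref{lemma:gap}. By \eqref{eq:xy}, each pair $(x,y)$ arises from only $O(X^{4-\eta})$ elements $\gamma$ with $|c|\le X$.

We now show that there are too few pairs. Fix $\theta>0$ with $A\theta<\eta/2$, and put
\[
Z(X)=\sum_{\substack{\gamma\in\cD,\ |c|\le X\\ c\text{ good}}}\Nm(c)^\theta,\qquad\mu=\limsup_{X\to\infty}\frac{\log Z(X)}{\log X}<\infty .
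\]
Because $f=f'$, the corresponding sum over $\cD'$ is a constant multiple of $Z(X)$. So Lemma \ref{lemma:sieve} gives, for every $\epsilon>0$,
\begin{equation}
\label{eq:heights}
\sum_{\gamma\in\cD,\ |c|\le X}H(\gamma)^\theta+\sum_{\gamma'\in\cD',\ |c'|\le X}H(\gamma')^\theta\ll X^{\mu+\epsilon}.
\end{equation}
Since $\sum_\cD|c|^{-2s}$ diverges for $s<2$, it follows that $\mu\ge4$.

Choose arbitrarily large $X$ with $Z(X)\ge X^{\mu-\epsilon}$. Discard from $Z(X)$ the terms for which $H(\gamma)$ or $H(\gamma')$ exceeds $X^{3\epsilon/\theta}\Nm(c)$. By \eqref{eq:heights} and the bound on the fibers of $\gamma\mapsto\gamma'$, they contribute $O(X^{\mu-2\epsilon})$. Each term is $O(X^{A\theta})$, so the number of remaining terms is $\gg X^{4-\epsilon-\eta/2}$.

For a remaining term, the height of $x$ relative to $L$ is
\[
\prod_{v\in V}\max(1,|x|_v)\ll\frac{H(\gamma)}{\Nm(c)}\cdot\frac{H(\gamma')}{\Nm(c)}\le X^{6\epsilon/\theta},
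\]
and the same bound holds for $y$. The field $L$ has $O(B^2)$ elements of height at most $B$, by Schanuel's theorem \cite{Sc}. So $O(X^{24\epsilon/\theta})$ pairs $(x,y)$ occur, and
\[
X^{4-\epsilon-\eta/2}\ll X^{24\epsilon/\theta}\cdot X^{4-\eta}.
\]
The numbers $\eta$ and $\theta$ do not depend on $\epsilon$. For small $\epsilon$, this is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Manifolds and knots determined by their length spectra}
\label{sec:knots}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k$ to be the trace field of $M$. Proposition \ref{prop:series} verifies the hypotheses of Theorem \ref{thm:cusp}.
\end{proof}

\begin{cor}
Let $M$ be as in Theorem \ref{thm:main}. All manifolds with the length spectrum of $M$ are covers, of the same degree, of a single orientable orbifold. If $M$ covers no other orientable orbifold, then its length spectrum determines it up to isometry.
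\end{cor}

\begin{proof}
Since $M$ is non-arithmetic, its commensurability class has a unique minimal orientable orbifold, by Margulis \cite{Ma}. The volumes agree by \cite[Theorem 2]{Ke}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knots}]
Replace $K'$ by its mirror image if necessary. By Theorem \ref{thm:main}, the two complements are then commensurable as oriented manifolds. Their common cusp field lies in a chiral field, so it is neither $\Q(i)$ nor $\Q(\sqrt{-3})$. By Neumann--Reid \cite{NR}, neither knot has hidden symmetries. Boileau--Boyer--Cebanu--Walsh \cite[Theorems 1.4(1) and 1.7(3)]{BBCW} proved that distinct commensurable knots without hidden symmetries have different volumes. Our volumes agree by \cite[Theorem 2]{Ke}, so $K'=K$.
\end{proof}

\subsection{Closing remarks}

The examples of \cite{Mi,FM} show that a long initial segment of the length spectrum need not determine the commensurability class. Our argument uses analytic continuation at every stage, so it gives no estimate for where two spectra first differ.

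The assumption of one cusp makes the scattering determinant a single matrix entry, which starts the induction in Theorem \ref{thm:rigid}. With several cusps, only a determinant of cusp series is available.

\begin{question}
Does Theorem \ref{thm:main} hold for manifolds with several cusps?
\end{question}

Chirality lets us recover $c$ from $|c|$, and it provides the embedding $\sigma$. Complex lengths may replace the first use. When the trace field is imaginary quadratic, however, there is no Galois conjugate to twist by, other than the holonomy and its complex conjugate.

\begin{question}
Is every hyperbolic knot determined, up to mirror image, by the complex length spectrum of its complement?
\end{question}

\end{document}
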